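\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\fol}{\mathscr{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dep}{\mathfrak{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Generic foliations and simultaneous uniformization]{Generic polynomial foliations have no continuous simultaneous uniformization}
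\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fol$ be the foliation of $\C^2$ defined by a generic polynomial vector field of degree $n\geq2$. We prove that the leaves through a transversal disk, however small, cannot be uniformized holomorphically in the parameter by continuously varying domains of the Riemann sphere. Hence Ilyashenko's simultaneous uniformization conjecture, in the continuous form used in his persistence theorems, fails for almost every polynomial foliation.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bers~\cite{Bers}, a holomorphic family of compact Riemann surfaces over a disk can be uniformized by domains of the Riemann sphere, holomorphically in the parameter. At the end of the 1960s, Ilyashenko conjectured that the same holds for the leaves of a holomorphic foliation. His motivation was the persistence problem for complex limit cycles, which comes from the approach of Petrovskii and Landis to Hilbert's 16th problem.

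Let $\fol$ be a singular holomorphic foliation on a complex surface. A \emph{transversal} is a holomorphic immersion $\sigma$ of a disk $B$ into the regular set, transverse to the leaves. The universal covers $U_t$ of the leaves through the points $\sigma(t)$, $t\in B$, form a complex surface $U_\sigma$, called the \emph{covering manifold}. A \emph{simultaneous uniformization} of $\sigma$ is a holomorphic map $f\colon U_\sigma\to\PP^1$ that is injective on each $U_t$. It is \emph{continuous} if the domains $\Omega_t=f(U_t)$ depend continuously on $t$. Hausdorff continuity of the closures or of the complements of the $\Omega_t$ is enough for us, see Definition~\ref{defcont}. The uniformization of Bers is continuous. Ilyashenko~\cite{Il3} shows that a continuous uniformization, together with a boundedness condition, implies the persistence of limit cycles and the global extension of Poincar\'e maps. The following results are known on the conjecture itself.

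\begin{thm}\label{thmknown}
\begin{enumerate}
\item \emph{(Ilyashenko~\cite{Il1})} The covering manifolds of a polynomial vector field on $\C^2$ are Stein.
\item \emph{(Glutsyuk~\cite{Glu2,Glu3})} There is a foliation with isolated singularities on a certain affine algebraic surface, no transversal of which has a simultaneous uniformization.
\end{enumerate}
\end{thm}

Glutsyuk's examples are special, and he asks in~\cite{Glu2} what happens on $\C^2$ and $\PP^2$. The case of generic foliations of $\C^2$ or $\PP^2$, which is the one needed for the persistence problem, is recorded as open by Shcherbakov~\cite{Shch}. He obtains there a substitute that is only finitely smooth in the parameter. In the negative direction, Deroin and Guillot~\cite{DG} study uniformizing projective structures that are defined on the ambient manifold itself, which is a much stronger requirement. In this article, we settle the continuous form of the conjecture for generic polynomial foliations.

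\begin{thm}\label{mainthm}
Let $n\geq2$. For Lebesgue almost every polynomial vector field of degree $n$ on $\C^2$, no transversal has a continuous simultaneous uniformization.
\end{thm}

The genericity conditions are classical ones: all the singularities on $\PP^2$ are hyperbolic, and all the leaves in $\C^2$ are dense. Without an invariant line, we obtain the following.

\begin{thm}\label{thmP2}
Let $\fol$ be a foliation of degree $d\geq2$ on $\PP^2$ with only hyperbolic singularities. Suppose that every leaf accumulates on a singular point. Then there is a leaf $L$ such that no transversal meeting $L$ has a continuous simultaneous uniformization.
\end{thm}

The hypothesis on the leaves means that $\fol$ has no exceptional minimal set, in the sense of~\cite{CLS}. Continuity is really used in both theorems. We do not decide whether a generic foliation can have a discontinuous uniformization, see Remark~\ref{remcont}.

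Our starting point is the way singularities are handled in the proofs of finiteness of the hyperbolic entropy by Dinh, Nguy\^en and Sibony~\cite{DNS} and Bacher~\cite{Bac2}. Near a singularity, they compare leaves by the flow, and they measure time by the Poincar\'e metric. Points at distance $e^{-r}$ from the singularity then correspond to a hyperbolic time of order $\log r$ only, see~\cite[Lemmas~3.3 and~3.4]{Bac2}. In these works, this double exponential scale is the difficulty to overcome. Here it produces the obstruction: a transversal of radius $e^r$ is available at the cost of a time $O(\log r)$.

We take two such transversals and consider the Riemann surface $Y$ of a holonomy map between them. If a uniformization exists, the area theorem shows that the relevant part of $Y$ has at most $r^C$ sheets. Next, we join corresponding points of the two transversals by a geodesic, and we follow a point of this geodesic at time $\kappa\log r$. This point does not move holomorphically. As in~\cite{Bac2,DNS}, everything rests on bounding this defect. We do so by a Hardy inequality on $Y$, which is the main new tool. With polynomially many sheets, it forces the point to move almost holomorphically. The maximum principle then prevents it from following the corner of the leaf in the singular box, which is a contradiction.

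The Hardy inequality comes from a weighted version of the second variation formulas of Yamaguchi~\cite{Yam} and Wolpert~\cite{Wol}. We use it through a bounded primitive, in the manner of Donnelly--Fefferman~\cite{DF} and McMullen~\cite{McM}.

The paper is divided as follows. Section~\ref{secprel} recalls facts on the Poincar\'e metric and on covering manifolds. Section~\ref{seclocal} builds the large transversals. In Section~\ref{secreduc}, we reduce both theorems to a statement on two singularities. Section~\ref{secunif} studies the domains of a continuous uniformization, and Section~\ref{sechardy} proves the Hardy inequality. Section~\ref{secholo} is devoted to the surface $Y$. We conclude in Section~\ref{secend}.

\subsection*{Notations}
The unit disk is $\D$. The Poincar\'e metric $g_P$ has curvature $-1$ and is written as a length element. The associated distance on the universal cover of a leaf is $d_P$. Subscripts $t$ and $\bar t$ on functions denote complex derivatives. On a Riemann surface, gradients and the area element $dA$ refer to a local coordinate $t$, and the integrals we write do not depend on it.

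The parameter $r$ is always large. Constants $c,C,C_0,C_1,\dots$ are positive and independent of $r$. Those without an index may change from line to line. We write $A\asymp A'$ if $A/A'$ lies between two constants.

\section{Preliminaries}\label{secprel}

\subsection{Leafwise Poincar\'e metric}
Let $\fol$ be a holomorphic foliation with finite singular set $E$ on a compact K\"ahler surface $M$. A singularity is \emph{hyperbolic} if its two eigenvalues are non-zero and have a non-real ratio. It is then linearizable, by Poincar\'e's theorem. If the leaves are hyperbolic, write $g_P=2\|\cdot\|/\eta$ along the leaves, where $\|\cdot\|$ is the K\"ahler metric. The foliation is \emph{Brody-hyperbolic} if $\eta$ is bounded.

\emph{From now on, $\fol$ is Brody-hyperbolic and all its singularities are hyperbolic.} On $\PP^2$, in degree at least $2$, the first condition follows from the second by~\cite{Glu1,LN}.

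\begin{prop}\label{propeta}
\begin{enumerate}
\item \emph{(\cite[Proposition~3.3]{DNS}, \cite[Proposition~2.4]{Bac2})} On $M\setminus E$, we have $\eta\asymp\dist(\cdot,E)\,(1+|\log\dist(\cdot,E)|)$.
\item \emph{(\cite[Theorem~3.2]{DNS}, \cite{Bac1})} The function $\eta$ is continuous on $M\setminus E$.
\item \emph{(Brunella~\cite{Bru})} If $X$ is a non-vanishing local holomorphic vector field tangent to $\fol$, then $\log g_P(X)$ is plurisubharmonic.
\end{enumerate}
\end{prop}

Brunella completes the leaves by adding certain ends with finite holonomy at the singularities. There are none here, since the separatrices of a hyperbolic singularity have holonomy of infinite order.

\subsection{Covering manifolds}
Let $\sigma\colon B\to M\setminus E$ be a transversal. A point of $U_t$ is the homotopy class, with fixed endpoints, of a leafwise path starting at $\sigma(t)$. The constant path is the \emph{base point}. Lifting paths to nearby leaves makes $U_\sigma=\bigsqcup_{t\in B}U_t$ a complex surface~\cite{Il1,Bru}. The projection to $B$ is a submersion, and the endpoint map $\pi\colon U_\sigma\to M\setminus E$ is a local biholomorphism. A simultaneous uniformization $f$ identifies $U_\sigma$ with the open set $\{(t,x);\,x\in\Omega_t\}$ of $B\times\PP^1$.

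\begin{defn}\label{defcont}
A simultaneous uniformization is \emph{continuous} if, whenever $t_n\to t$ in $B$, every open disk contained in all the $\Omega_{t_n}$ meets $\Omega_t$.
\end{defn}

If the complements of the $\Omega_t$ are continuous for the Hausdorff distance, such a disk is contained in $\Omega_t$. If the closures are, it is contained in $\ov{\Omega_t}$. So the definition is satisfied in both cases.

\begin{rem}\label{rempull}
Let $\sigma,\sigma'$ be transversals over $B,B'$ and $h\colon B\to B'$ be holomorphic. Suppose that $\sigma(t)$ is joined to $\sigma'(h(t))$ by a leafwise path that depends continuously on $t$. Concatenation gives a holomorphic map $U_\sigma\to U_{\sigma'}$ which is an isomorphism on fibers. Hence a continuous uniformization of $\sigma'$ gives one of $\sigma$. We may also compose a continuous uniformization with a holomorphic family of M\"obius maps.
\end{rem}

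\section{Flow and hyperbolic time near a singularity}\label{seclocal}

\subsection{Sectors}
For each $a\in E$, fix coordinates $(z,w)$ near the closure of a unit bidisk $\B_a$ centered at $a$, in which $\fol$ is generated by $z\partial_z+\lambda w\partial_w$, with $\lambda\notin\R$. We take these bidisks with disjoint closures. Let $L_a$ be the leaf containing $\{w=0,\,z\neq0\}$. For $t,\zeta\in\C$, set
\[P(t,\zeta)=\big(e^\zeta,te^{\lambda\zeta}\big),\qquad\dep(t,\zeta)=\min\big(-\re\zeta,\,-\log|t|-\re(\lambda\zeta)\big).\]
We call $\dep$ the \emph{depth}. It is the opposite of the logarithm of the sup-norm of $P$. It is concave and Lipschitz in $\zeta$, and $\dep\leq|\zeta|$. The convex set $S_t=\{\zeta;\,\dep(t,\zeta)>0\}$ parametrizes a leaf of the restriction of $\fol$ to $\B_a$. With $\mu=e^{2i\pi\lambda}$, we have $|\mu|\neq1$ and
\begin{equation}\label{eqshift}P(t,\zeta)=P(\mu^kt,\zeta-2i\pi k),\qquad k\in\Z.\end{equation}

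\begin{lem}\label{lemsector}
Any lift of $P(t,\cdot)$ to the universal cover of the leaf maps $S_t$ biholomorphically onto a connected component of the preimage of $\B_a$. We call this component a \emph{sector}. On a sector,
\begin{equation}\label{eqmetric}g_P\asymp\frac{|d\zeta|}{1+\dep}.\end{equation}
The function $\log(1+\dep)$, extended by $0$ outside the sector, is $C_1$-Lipschitz for $d_P$.
\end{lem}

\begin{proof}
If $t\neq0$, the map $P(t,\cdot)$ is injective because $\lambda\notin\R$. If $t=0$, it is the universal covering of the punctured separatrix. The loop around the puncture has holonomy of infinite order, so it has infinite order in the fundamental group of the leaf. This proves the first assertion. Estimate~\eqref{eqmetric} is Proposition~\ref{propeta}(1), since $\|\partial P/\partial\zeta\|\asymp\|P\|$. The last assertion follows, because $\dep$ is Lipschitz in $\zeta$ and tends to $0$ at the boundary of the sector.
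\end{proof}

\subsection{Large transversals}
Since $\lambda\notin\R$, there is $\zeta_*\in\C$ with $\re\zeta_*=-1$ and $\re(\lambda\zeta_*)=-2$. Define
\[B=\{|t|<e^r\},\qquad\sigma_a(t)=P(t,r\zeta_*),\quad t\in B.\]
This is an embedded transversal, all the points of which have depth $r$. In a fiber $U_t$ of its covering manifold, the sector containing the base point is called the \emph{base sector}. We identify it with $S_t$, so that the base point is $\zeta=r\zeta_*$.

\begin{lem}\label{lemlarge}
If some transversal meeting $L_a$ has a continuous uniformization, then so does $\sigma_a$, for every large $r$.
\end{lem}

\begin{proof}
By holonomy along a path in $L_a$ and Remark~\ref{rempull}, the restriction of $\sigma_a$ to a small disk $B'$ centered at $0$ has a continuous uniformization. Choose $k\in\Z$ with $\mu^kB\subset B'$. By~\eqref{eqshift}, $\sigma_a(t)=P(\mu^kt,r\zeta_*-2i\pi k)$. A segment in the convex set $S_{\mu^kt}$ joins this point to $\sigma_a(\mu^kt)$. We apply Remark~\ref{rempull} again.
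\end{proof}

\section{Reduction to a pair of singularities}\label{secreduc}

\begin{defn}
Two singularities $a_1,a_2$, possibly equal, are \emph{linked} if there is a leafwise path $\gamma_0$ from $\B_{a_1}\setminus\{z=0\}$ to $\B_{a_2}\setminus\{z=0\}$ whose lift to the universal cover has its endpoints in two different sectors.
\end{defn}

\begin{thm}\label{thmlinked}
Let $\fol$ be a Brody-hyperbolic foliation with only hyperbolic singularities on a compact K\"ahler surface. If $a_1$ and $a_2$ are linked, then there is $j\in\{1,2\}$ such that no transversal meeting $L_{a_j}$ has a continuous uniformization.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
For almost every vector field of degree $n$, the extension to $\PP^2$ has degree $n$, the line at infinity is invariant, the singularities are hyperbolic, and every leaf in $\C^2$ is dense. This goes back to Khudai-Verenov and Ilyashenko, see~\cite{Il2} and~\cite[Chapter~V]{IY}. In particular, the leaves in $\C^2$ are also leaves in $\PP^2$. Take a singularity $a\in\C^2$. The leaf $L_a$ is dense, so it meets every transversal. The leaves of the restriction of $\fol$ to $\B_a$ are nowhere dense, so $L_a$ contains infinitely many of them. Therefore $a$ is linked to itself, and Theorem~\ref{thmlinked} applies.
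\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmP2}]
For $a\in E$, the union $W_a$ of $\B_a$ and of the leaves meeting it is open. By hypothesis, the $W_a$ cover $\PP^2$. There are $d^2+d+1\geq2$ of them, so two of them meet. Their intersection is open. Hence it contains a leaf that contains no separatrix, and this leaf links two different singularities.
\end{proof}

The rest of the article proves Theorem~\ref{thmlinked} by contradiction. By Lemma~\ref{lemlarge}, we suppose that $\sigma_1=\sigma_{a_1}$ and $\sigma_2=\sigma_{a_2}$ have continuous uniformizations $f_1,f_2$, for a large $r$. Composing with M\"obius maps, we normalize them in the base sector by
\begin{equation}\label{eqnorm}f_j(t,\zeta)=\frac1{\zeta-r\zeta_*}+O(\zeta-r\zeta_*).\end{equation}

\section{The domains of a continuous uniformization}\label{secunif}

In this section, $f$ is one of the $f_j$. We use freely the classical theory of univalent functions, for which we refer to~\cite{Dur}. By~\eqref{eqnorm}, the image by $f$ of the disk $\{|\zeta-r\zeta_*|<1\}$ of the base sector has a complement of area at most $\pi$, which is contained in $\{|x|\leq2\}$. In particular, $\infty\in\Omega_t$ and $K_t=\PP^1\setminus\Omega_t\subset\{|x|\leq2\}$. Let $F_t\colon\D\to\Omega_t$ be the conformal map with $F_t(\xi)=c(t)/\xi+O(1)$ and $c(t)>0$.

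\begin{lem}\label{lemkernel}
\begin{enumerate}
\item The map $(t,\xi)\mapsto F_t(\xi)$ is continuous.
\item If $(t_n,x_n)\to(t,x)$ in $B\times\C$ and $\dist(x_n,K_{t_n})\geq\eps>0$, then $x\in\Omega_t$.
\end{enumerate}
\end{lem}

\begin{proof}
The number $2c(t)$ is the density of $g_P$ at the base point, in the coordinate $\zeta$. It is continuous by Proposition~\ref{propeta}(2). If $t_n\to t$, the $F_{t_n}$ form a normal family. By Carath\'eodory's theorem, the limit of a subsequence is a conformal map onto the kernel of the corresponding domains. This kernel contains $\Omega_t$, because the image of $U_\sigma$ in $B\times\PP^1$ is open. The leading coefficient of the limit is $c(t)$. By Schwarz lemma, the kernel is $\Omega_t$ and the limit is $F_t$. This proves~(1).

For~(2), the disk $\Delta$ of center $x$ and radius $\eps/2$ lies in $\Omega_{t_n}$ for $n$ large. By Definition~\ref{defcont}, $\Delta\cup\Omega_t$ is connected. Each of its compact subsets lies in $\Omega_{t_n}$ for $n$ large. So it is contained in the kernel, which is $\Omega_t$.
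\end{proof}

The next lemma is a form of Berndtsson's theorem on the variation of Bergman kernels~\cite{Ber}. For smooth families, it is due to Hamano, Maitani and Yamaguchi~\cite{HMY}. We give the short argument of Guan and Zhou~\cite{GZ}.

\begin{lem}\label{lempsh}
The continuous function $b(t,x)=-\log\big(1-|F_t^{-1}(x)|^2\big)$ is plurisubharmonic on $\Omega^\circ=\{(t,x)\in B\times\C;\,x\in\Omega_t\}$.
\end{lem}

\begin{proof}
First, we show that $\Omega^\circ$ is pseudoconvex. Let $\varrho(t,x)|dx|$ be the Poincar\'e metric of $\Omega_t$. By Proposition~\ref{propeta}(3), $\log\varrho$ is plurisubharmonic. Let $(t_n,x_n)\in\Omega^\circ$ tend to a boundary point in $B\times\C$. By Lemma~\ref{lemkernel}, $|F_{t_n}^{-1}(x_n)|\to1$ and $\dist(x_n,K_{t_n})\to0$. For $n$ large, Koebe's one-quarter theorem gives $\varrho(t_n,x_n)\geq1/(4\dist(x_n,K_{t_n}))$. So $\log\varrho$ tends to $+\infty$ at such boundary points, and $\Omega^\circ$ is pseudoconvex.

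For a holomorphic form $\alpha=h\,dx$ on $\Omega_t$, set $\|\alpha\|^2=\int|h|^2dA$. Expanding in powers of $\xi=F_t^{-1}(x)$, we get
\[\max_{\|\alpha\|=1}\Big|\int_\infty^x\alpha\Big|^2=\frac1\pi\sum_{k\geq1}\frac{|\xi|^{2k}}k=\frac{b(t,x)}\pi.\]
Let $t\mapsto x(t)$ be a holomorphic section of $\Omega^\circ$ over a disk $\Delta$ of center $t_0$, and let $\alpha$ be extremal for $(t_0,x(t_0))$. By the optimal Ohsawa--Takegoshi theorem~\cite[Theorem~1]{Blo}, $\alpha$ extends to a holomorphic family $\alpha_t=H(t,x)\,dx$ on the part of $\Omega^\circ$ over $\Delta$, such that the mean of $\|\alpha_t\|^2$ on $\Delta$ is at most $1$. Since it is square integrable, this family extends across $x=\infty$. The function $t\mapsto\int_\infty^{x(t)}\alpha_t$ is holomorphic. By the mean value property and Cauchy--Schwarz inequality, $b(t_0,x(t_0))$ is at most the mean of $b(t,x(t))$ on $\Delta$. Thus $b$ is subharmonic on non-vertical lines. Being continuous, it is plurisubharmonic.
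\end{proof}

\begin{lem}\label{lemsmooth}
Let $R'<e^r$ and $\Lambda>0$. There are disks $D_t\subset\Omega_t$, for $|t|<R'$, with the following properties.
\begin{enumerate}
\item The $\partial D_t$ are smooth Jordan curves that depend smoothly on $t$, and the union of the $\{t\}\times D_t$ is Levi pseudoconvex along them.
\item The disk $D_t$ contains the $d_P$-ball of center $\infty$ and radius $\Lambda$. On this ball, the Poincar\'e metric $g'$ of $D_t$ satisfies $g_P\leq g'\leq2g_P$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $b_0$ large. By Lemma~\ref{lemkernel}(1), the set $\{b=b_0,\,|t|\leq R'\}$ is compact in $\Omega^\circ$, and the derivatives of $b$ in $x,\bar x$ are continuous in $(t,x)$. Near this set, regularize $b$ by convolution in $\C^2$. We get a smooth plurisubharmonic function which is $\mathscr C^1$-close to $b$ on each fiber. Its level set of value $b_0$ gives~(1). If $b_0$ is large enough, $D_t$ contains the ball of radius $\Lambda+2$. Schwarz lemma, applied to balls of radius $2$, gives~(2).
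\end{proof}

\section{A Hardy inequality for families of disks}\label{sechardy}

This section is independent of the foliation. Let $Y$ be a Riemann surface, with local coordinate $t$. Let $D_t\subset\PP^1$ be a family of disks over $Y$ that contain $x_0=\infty$ and satisfy property~(1) of Lemma~\ref{lemsmooth}. Let $x_1\colon Y\to\C$ be holomorphic, with $x_1(t)\in D_t$. Denote by $d'$ the Poincar\'e distance of $D_t$.

\subsection{Coordinates along the geodesic}
The double cover of $D_t$ branched at $x_0$ and $x_1$ is the annulus
\[A_t=\{\nu\in\PP^1;\,x_1(t)+\nu^2\in D_t\}.\]
These annuli still form a smooth family with pseudoconvex boundary. Write $A_t=\Sigma/\ell(t)\Z$, where $\Sigma=\{Z=u+iv;\,0<v<\pi\}$ and $\ell(t)>0$. After a real translation, the involution $\nu\mapsto-\nu$ reads $Z\mapsto i\pi-Z$, and $Z=i\pi/2$ lies over $x_0$. The induced holomorphic map $\Phi_t\colon\Sigma\to D_t$ is then uniquely determined. Since $v/\pi$ is the harmonic measure of a boundary component of $A_t$, the coordinate $Z$ depends smoothly on $(t,\nu)$ up to the boundary. Set
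\[x(t,u)=\Phi_t(u+i\pi/2).\]

\begin{lem}\label{lemgeod}
Suppose that $d'(x_0,x_1)\geq3$ and $0\leq u\leq d'(x_0,x_1)$. Then $x(t,u)$ lies on the geodesic segment $[x_0,x_1]$ of $D_t$, and
\[cu-C\leq d'(x_0,x(t,u))\leq u.\]
\end{lem}

\begin{proof}
The reflection in the geodesic through $x_0$ and $x_1$ lifts to an isometry of $A_t$ that fixes the preimage of $[x_0,x_1]$ pointwise. This preimage is thus the closed geodesic $\{v=\pi/2\}$, on which $u$ is the arc length. The point $x(t,u)$ runs through $[x_0,x_1]$ as $u$ goes from $0$ to $\ell/2$. Schwarz lemma gives the upper bound, and also $\ell/2\geq d'(x_0,x_1)$.

At a point at distance at least $1$ from $x_0$ and $x_1$, the ball of radius $1$ lifts to $A_t$. There, the metric of $A_t$ is at most $C$ times that of $D_t$. The ball of radius $2$ around an endpoint has a disk as preimage. So the part of the segment within distance $1$ of this endpoint has bounded length in $A_t$. The lower bound follows.
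\end{proof}

Let $Q=\partial Z/\partial\bar t$, the derivative being taken at fixed $\nu$. \emph{We regard $Q$ as a function of $(t,Z)$}, and denote by $Q'$ and $Q_t$ its derivatives in these variables. It is holomorphic in $Z$ and smooth up to the boundary, and $Q\,d\bar t$ does not depend on the coordinate $t$. A holomorphic function $H$ on the family, written in the variables $(t,Z)$, satisfies
\begin{equation}\label{eqCR}H_{\bar t}=-Q\,\frac{\partial H}{\partial Z}.\end{equation}
Since $Z=i\pi/2$ on the section $\nu=\infty$, and since $Z+\ell(t)$ is another determination of $Z$,
\[Q(t,i\pi/2)=0,\qquad Q(t,Z+\ell)=Q(t,Z)+\ell_{\bar t}.\]
Hence $Q'$ is bounded, and $Q$, $Q_t$, $Q'_t$ grow at most linearly in $u$, locally uniformly in $t$.

\begin{lem}\label{lemlevi}
The function $\im(Q_t+\ov QQ')$ is non-positive on $\{v=0\}$ and non-negative on $\{v=\pi\}$.
\end{lem}

\begin{proof}
By~\eqref{eqCR}, the vectors of type $(0,1)$ are spanned by $\partial_{\bar Z}$ and $\partial_{\bar t}+Q\partial_Z$. Those tangent to the boundary are spanned by $\ov V=\partial_{\bar t}+Q\partial_u$, and
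\[[V,\ov V]=2i\im(Q_t+\ov QQ')\,\partial_u.\]
The Levi form of a defining function $\rho$ is $\partial\bar\partial\rho(V,\ov V)=\partial\rho([V,\ov V])$. We have $\partial\rho(\partial_u)=i/2$ for $\rho=-v$, and $\partial\rho(\partial_u)=-i/2$ for $\rho=v-\pi$. We conclude by pseudoconvexity.
\end{proof}

\subsection{The inequality}
Let $N$ be a large absolute constant, which is fixed in the next proof. Define
\[m(u)=(N+|u|)^{-4},\qquad\En(t)=\int_\Sigma m(u)\,|Q'(t,Z)|^2\,du\,dv.\]
The measure $\En\,dA$ is well defined on $Y$. The role of the weight is to make the constants below independent of the length $\ell$, on which we have no control.

\begin{prop}\label{prophardy}
For every real Lipschitz function $\varphi$ with compact support in $Y$,
\begin{equation}\label{eqhardy}\int_Y\varphi^2\En\,dA\leq25\int_Y|\nabla\varphi|^2dA.\end{equation}
Moreover, there is an absolute constant $C$ such that for $u\geq0$,
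\begin{equation}\label{eqQ}|Q(t,u+i\pi/2)|^2\leq C(1+u)^6\,\En(t).\end{equation}
\end{prop}

\begin{proof}
The mean value inequality gives $|Q'(t,u+i\pi/2)|^2\leq C(1+u)^4\En$. Integrating from $u=0$, we get~\eqref{eqQ}.

For~\eqref{eqhardy}, set $\Theta(t)=\int_\Sigma mQ'\,du\,dv$. Then $\Theta\,d\bar t$ is a global form on $Y$. For $N\geq2$, we have $\int_\Sigma m\leq1$, so that $|\Theta|^2\leq\En$. We claim that
\begin{equation}\label{eqclaim}\re\Theta_t\geq\En/5.\end{equation}
Since $Q_t$ is holomorphic in $Z$, we have $\re Q_t'=\partial_v\im Q_t$. By Lemma~\ref{lemlevi},
\[\re\Theta_t=\int_\R m\,\big[\im Q_t\big]_{v=0}^{v=\pi}\,du\geq-\int_\R m\,\big[\im(\ov QQ')\big]_{v=0}^{v=\pi}\,du.\]
A direct computation gives $-\partial_v\im(\ov QQ')=2|Q'|^2-\partial_u\re(\ov QQ')$. We integrate by parts in $u$ and use $|m'|=4(N+|u|)^{-5}$. This yields
\begin{equation}\label{eqlow}\re\Theta_t\geq2\En+\int_\Sigma m'\re(\ov QQ')\geq2\En-4\sqrt{\En I},\qquad I=\int_\Sigma\frac{|Q|^2}{(N+|u|)^6}.\end{equation}
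Integrating $I$ by parts on each half $\{\pm u>0\}$ of the strip, we get
\[I\leq\frac2{5N^5}\int_0^\pi|Q(t,iv)|^2dv+\frac25\sqrt{\En I}.\]
The function $Q$ has mean zero on the disk of center $i\pi/2$ and radius $1$. By the Poincar\'e and trace inequalities in the rectangle $\Sigma\cap\{|u|<1\}$,
\[\int_0^\pi|Q(t,iv)|^2dv\leq C\int_{\Sigma\cap\{|u|<1\}}|Q'|^2\leq C(N+1)^4\En.\]
Thus $I\leq\frac25\sqrt{\En I}+\frac CN\En$. We fix $N$ so large that this implies $\sqrt I\leq\frac9{20}\sqrt\En$. Then~\eqref{eqlow} gives~\eqref{eqclaim}.

Finally, by~\eqref{eqclaim} and Stokes' formula,
\[\frac15\int_Y\varphi^2\En\,dA\leq\re\int_Y\varphi^2\Theta_t\,dA=-2\re\int_Y\varphi\,\varphi_t\,\Theta\,dA\leq\int_Y|\varphi|\,|\nabla\varphi|\sqrt\En\,dA.\]
We conclude by Cauchy--Schwarz inequality.
\end{proof}

\section{The Riemann surface of the holonomy}\label{secholo}

\subsection{Construction}
We return to the setting of Section~\ref{secreduc}. The set $\pi^{-1}(\sigma_2(B))$ is a smooth curve in $U_{\sigma_1}$, transverse to the fibers. Its points are the classes of leafwise paths from some $\sigma_1(t_1)$ to some $\sigma_2(t_2)$. Both $t_1$ and $t_2$ are local coordinates on it. Reversing the paths identifies it with the curve $\pi^{-1}(\sigma_1(B))\subset U_{\sigma_2}$, so the two indices play symmetric roles.

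Let $(t_j^0,\zeta_j^0)$, $j=1,2$, be flow coordinates of the endpoints of $\gamma_0$. For $t_1$ in a small neighbourhood of $t_1^0$, the path $\gamma_0$ lifts to a path of bounded length from $(t_1,\zeta_1^0)$ to $(t_2,\zeta_2^0)$, where $t_2$ is a univalent function of $t_1$. This neighbourhood does not depend on $r$. We extend the lifted path at both ends by the segments $[\zeta_j^0,r\zeta_*]\subset S_{t_j}$. We obtain an open subset $\Nb$ of our curve, and a path $\gamma_y$ representing each $y\in\Nb$. Let $y_0\in\Nb$ be the point with $t_1=t_1^0$. Let $Y$ be the connected component of the curve that contains $\Nb$.

\begin{lem}\label{lempath}
\begin{enumerate}
\item No point of $Y$ lies in the base sector of its fiber.
\item For $y\in\Nb$, the path $\gamma_y$ has length at most $C\log r$. Its lift to the universal cover is a quasi-geodesic, with constants independent of $r$.
\end{enumerate}
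\end{lem}

\begin{proof}
Point~(1) is clear if $a_1\neq a_2$. If $a_1=a_2$, by~\eqref{eqshift}, the points of the curve that lie in a base sector are those with $\zeta=r\zeta_*+2i\pi k$ and $t_2=\mu^kt_1$. For each $k$, they form the graph of a section over $B\cap\mu^{-k}B$. This graph is open and closed in the curve. It does not contain $y_0$, by the choice of $\gamma_0$. So it is disjoint from $Y$.

For~(2), consider the point $\zeta=(1-s)\zeta_j^0+sr\zeta_*$ of one of the two segments. By concavity, $sr\leq\dep\leq|\zeta|\leq C(1+sr)$. By~\eqref{eqmetric}, the length between two parameters $s<s'$ is at most
\begin{equation}\label{eqseg}C\log\frac{1+s'r}{1+sr}.\end{equation}
This bounds the length of $\gamma_y$. Let $\theta$ be equal to $\log(1+\dep)$ on the base sector, to $-\log(1+\dep)$ on the sector of $y$, and to $0$ elsewhere. It is Lipschitz by Lemma~\ref{lemsector}, and bounded on the middle part of $\gamma_y$. By~\eqref{eqseg}, the length of $\gamma_y$ between two points $x,x'$ is at most $C|\theta(x)-\theta(x')|+C\leq Cd_P(x,x')+C$.
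\end{proof}

\subsection{Counting the sheets}
Near a point $y\in Y\subset U_{\sigma_1}$, we use the flow coordinates of $\B_{a_2}$ in which $y=(t_2,r\zeta_*)$. Define $g_1(y)=\frac{\partial f_1}{\partial\zeta}(y)$. This is a holomorphic function on $Y$ without zeros. Exchanging the indices, we define $g_2$ on $Y$ from $f_2$. Set $R=e^r/2$.

\begin{lem}\label{lemcount}
Let $j\in\{1,2\}$.
\begin{enumerate}
\item For every $t\in B$, the sum of the $|g_j(y)|^2$ over the $y\in Y$ with $t_j(y)=t$ is at most~$1$.
\item For $\eps>0$, the set $\{y\in Y;\,|t_1|\leq R,\,|t_2|\leq R,\,|g_j|\geq\eps\}$ is compact.
\item We have $|g_j(y_0)|\geq r^{-C_2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may suppose that $j=1$. For $y\in Y\cap U_t$, consider the disk $\{|\zeta-r\zeta_*|<1\}$ in the sector of $y$. Two points of $Y$ in the same sector differ by a multiple of $2i\pi$. So these disks are pairwise disjoint. By Lemma~\ref{lempath}(1), they are also disjoint from the base sector. Their images by $f_1$ are therefore disjoint subsets of a set of area at most $\pi$, contained in $\{|x|\leq2\}$. Each image has area at least $\pi|g_1(y)|^2$. This proves~(1).

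By Koebe's theorem, $\dist(f_1(y),K_t)\geq|g_1(y)|/4$. By Lemma~\ref{lemkernel}(2), any sequence of the set in~(2) has a subsequence that converges in $U_{\sigma_1}$. The limit projects to $\sigma_2(\{|t|\leq R\})$, so it belongs to $Y$. This proves~(2).

For~(3), let $t=t_1^0$ and $\xi=F_t^{-1}(f_1(y_0))$. Loewner's distortion theorem for univalent functions with a pole~\cite[Chapter~4]{Dur} gives $|F_t'(\xi)|\geq c(t)(1-|\xi|^2)$. By~\eqref{eqmetric}, $c(t)\asymp1/r$ and $|d\xi/d\zeta|\asymp(1-|\xi|^2)/r$ at $y_0$. By Lemma~\ref{lempath}(2), $1-|\xi|^2\geq r^{-C}$. The result follows.
\end{proof}

The function $\psi=-\log|g_1g_2|$ is harmonic and non-negative on $Y$, and $\psi(y_0)\leq2C_2\log r$. Set $K=4C_2$. Let $\Dom$ be the connected component of $y_0$ in
\[\{y\in Y;\,|t_1|<R,\ |t_2|<R,\ \psi<K\log r\}.\]
By Lemma~\ref{lemcount}, $\Dom$ is relatively compact in $Y$, and
\begin{equation}\label{eqsheets}t_1\text{ and }t_2\text{ take each value at most }r^{2K}\text{ times on }\Dom.\end{equation}
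Each boundary point of $\Dom$ lies on a level curve of a harmonic function, outside $\Dom$. So $\Dom$ is regular for the Dirichlet problem. Let $\omega_0$ be its harmonic measure at $y_0$. Since $\psi(y_0)=\int\psi\,d\omega_0$, the set $\{\psi=K\log r\}$ has measure at most $1/2$. Exchanging the indices if necessary, we suppose from now on that
\begin{equation}\label{eqexit}\omega_0\big(\{|t_1|=R\}\big)\geq\frac14.\end{equation}
We write $t=t_1$ and $\lambda$ for the eigenvalue ratio at $a_1$, and we identify $U_t$ with $\Omega_t$ by $f_1$.

\section{End of proof of Theorem~\ref{thmlinked}}\label{secend}

\subsection{An almost holomorphic function}
Let $Y'$ be a relatively compact connected neighbourhood of $\ov\Dom$ in $Y$. Choose $R'<e^r$ with $|t|<R'$ on $Y'$. Choose $\Lambda\geq r$ larger than the distance from any $y\in Y'$ to the base point of its fiber. We apply Section~\ref{sechardy} over $Y'$, to the disks $D_t$ of Lemma~\ref{lemsmooth} and to $x_1(y)=f_1(y)$.

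Set $u_1=\frac1{3C_1}\log r$. By Lemmas~\ref{lemsector} and~\ref{lempath}(1), $d'(x_0,x_1)\geq d_P(x_0,x_1)\geq3u_1$. Let $\hat x(y)$ be the point of parameter $u_1$ given by Lemma~\ref{lemgeod}. It lies on the geodesic $[x_0,x_1]$ of $D_t$, and
\begin{equation}\label{eqdist}c_0\log r\leq d'(x_0,\hat x)\leq u_1\end{equation}
for some constant $c_0>0$. By Lemma~\ref{lemsector}, $\hat x$ belongs to the base sector and its depth satisfies $1+\dep\geq r^{2/3}$. Denote by $\beta(y)\in S_t$ its flow coordinate. For $\delta>0$, define
\[\tau=r^{1-\delta},\qquad k=\frac\tau{\tau-\beta}.\]
The function $k$ is smooth on $Y'$, and $|k|\leq1$ because $\re\beta<0$.

\begin{lem}\label{lemk}
If the constant $\delta$ is small enough, then
\begin{enumerate}
\item $|k-1|\leq Cr^{-\delta}$ on $\Nb\cap Y'$;
\item $|k|\leq Cr^{-\delta}$ on $Y'\cap\{|t|\geq R/4\}$;
\item $|k_{\bar t}|^2\leq Cr^{-2\delta}(\log r)^6\,\En$ on $Y'$.
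\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $y\in\Nb\cap Y'$. By Lemmas~\ref{lempath}(2) and~\ref{lemsmooth}(2), the lift of $\gamma_y$ is a uniform quasi-geodesic of $D_t$ from $x_0$ to $x_1$. By the Morse lemma, $\hat x$ is at bounded distance from one of its points $x$. Then $x$ lies in the base sector and has large depth, so it belongs to the segment $[\zeta_1^0,r\zeta_*]$. Let $s$ be its parameter. By~\eqref{eqseg} and~\eqref{eqdist}, $1+sr\leq Cr^{1-c}$, with $c$ independent of $\delta$. The depth and the modulus of the flow coordinate of $x$ are thus $O(r^{1-c})$. Along the geodesic from $x$ to $\hat x$, the depth changes by a bounded factor. By~\eqref{eqmetric}, $|\beta|\leq Cr^{1-c}$. This gives~(1) if $2\delta\leq c$.

(2) Since $\beta\in S_t$, we have $-\re(\lambda\beta)>\log|t|$. If $|t|\geq R/4$, this gives $|\beta|\geq cr$.

(3) Denote by $\dep$ the depth of $\hat x$. The Poincar\'e metric of $\Sigma$ is $|dZ|$ on $\{v=\pi/2\}$. By Schwarz lemma and~\eqref{eqmetric}, $|\partial\zeta/\partial Z|\leq C\dep$ at $\hat x$. By~\eqref{eqCR}, $|\beta_{\bar t}|\leq C\dep\,|Q(t,u_1+i\pi/2)|$. Moreover, $|\tau-\beta|^2\geq\frac12(\tau+|\beta|)^2$. In view of~\eqref{eqQ}, it is enough to show that
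\[\frac{\tau\dep}{(\tau+|\beta|)^2}\leq r^{-\delta}.\]
Suppose the contrary. Since $\dep\leq|\beta|$, we get $|\beta|<r$ and $\dep>r^{1-2\delta}$. By concavity of the depth and~\eqref{eqmetric}, the segment from $r\zeta_*$ to $\beta$ has length at most
\[C\int_0^1\frac{r\,ds}{(1-s)r+sr^{1-2\delta}}\leq C(1+\delta\log r).\]
By Lemma~\ref{lemsmooth}(2), $d'(x_0,\hat x)\leq2C(1+\delta\log r)$. This contradicts~\eqref{eqdist} if $\delta$ is small.
\end{proof}

\subsection{Comparison of two averages}
Let $G$ be the Green function of $\Dom$, with $-\Delta G$ the Dirac mass at $y_0$. For a regular value $s>0$ of $G$, let $\omega_s$ be the harmonic measure of $\{G>s\}$ at $y_0$. It is the probability measure on $\{G=s\}$ with density $|\nabla G|$. By the coarea formula,
\begin{equation}\label{eqcoarea}\int_{\{s<G<s'\}}\frac{|\nabla G|^2}G\,dA=\log\frac{s'}s,\qquad0<s<s'.\end{equation}
Choose regular values $s_0\in\big[\frac1{64\pi}r^{-2K},\frac1{32\pi}r^{-2K}\big]$ and $s_1\in[r,2r]$. Note that $\log(s_1/s_0)\leq C\log r$.

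\begin{lem}\label{lemlevels}
The measure $\omega_{s_1}$ is supported in $\Nb$, and $\omega_{s_0}(\{|t|\geq R/4\})\geq1/16$.
\end{lem}

\begin{proof}
By the maximum principle, $G\leq\frac1{2\pi}\log\frac{2R}{|t-t_1^0|}$. So $|t-t_1^0|\leq e^{-r}$ on the connected set $\{G\geq s_1\}$, which contains $y_0$. Since $\Nb$ is a sheet of $Y$ over a fixed neighbourhood of $t_1^0$, this set is contained in $\Nb$.

For $s=0$ or $s=s_0$, Green's formula gives $\int|t|^2d\omega_s=|t_1^0|^2+4\int_\Dom\max(G-s,0)\,dA$, where $dA$ refers to the coordinate $t$. By~\eqref{eqsheets},
\[\int|t|^2d\omega_0-\int|t|^2d\omega_{s_0}=4\int_\Dom\min(G,s_0)\,dA\leq4s_0\,\pi R^2r^{2K}\leq\frac{R^2}8.\]
With~\eqref{eqexit}, we get $\int|t|^2d\omega_{s_0}\geq R^2/8$. Since $|t|\leq R$ on $\Dom$, the second assertion follows.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thmlinked}]
By Lemma~\ref{lemlevels} and points~(1) and~(2) of Lemma~\ref{lemk},
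\begin{equation}\label{eqgap}\Big|\int k\,d\omega_{s_1}-\int k\,d\omega_{s_0}\Big|\geq\frac1{16}-Cr^{-\delta}.\end{equation}
Let $W=\{s_0<G<s_1\}$. The function $G$ is harmonic on $W$. It is locally constant on $\partial W$, so that $\int_WdG\wedge dk=0$. Therefore,
\[\int k\,d\omega_{s_1}-\int k\,d\omega_{s_0}=\int_W\nabla G\cdot\nabla k\,dA=4\int_WG_t\,k_{\bar t}\,dA.\]
By Cauchy--Schwarz inequality, \eqref{eqcoarea} and Lemma~\ref{lemk}(3),
\begin{equation}\label{eqCS}\Big|\int k\,d\omega_{s_1}-\int k\,d\omega_{s_0}\Big|^2\leq C(\log r)\,r^{-2\delta}(\log r)^6\int_WG\,\En\,dA.\end{equation}
We apply~\eqref{eqhardy} to $\varphi=\max\big(\sqrt{\min(G,s_1)}-\frac12\sqrt{s_0},\,0\big)$. This function is Lipschitz with compact support in $\Dom$, and $\varphi^2\geq G/4$ on $W$. Using~\eqref{eqcoarea} again,
\[\int_WG\,\En\,dA\leq100\int_\Dom|\nabla\varphi|^2dA=25\log\frac{4s_1}{s_0}\leq C\log r.\]
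So the right hand side of~\eqref{eqCS} is at most $Cr^{-2\delta}(\log r)^8$. For $r$ large, this contradicts~\eqref{eqgap}.
\end{proof}

\begin{rem}\label{remcont}
Continuity enters only through Lemma~\ref{lemkernel}(2). That statement is used for the pseudoconvexity of $\Omega^\circ$, which for polynomial foliations also follows from Theorem~\ref{thmknown}(1), and for the compactness of $\ov\Dom$. Without it, the harmonic measure of $\Dom$ could charge the ideal boundary of $Y$, and we could not derive~\eqref{eqexit}.
\end{rem}

\end{document}
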